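\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}

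\begin{document}

\title{Fixed vectors of arbitrary compact open subgroups in representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be an irreducible smooth representation of a reductive group $G$ over a $p$-adic field. We determine the optimal exponent of growth of the multiplicity in $\pi$ of an arbitrary irreducible representation $\tau$ of an arbitrary compact open subgroup $J$. For almost simple $G$, the multiplicity is $O\bigl((\dim\tau/\vol J)^{\delta+\eps}\bigr)$, where $\delta$ is the Gelfand--Kirillov dimension of $\pi$ divided by $\dim G$. In particular, in every rank, a $K$-type $\tau$ occurs in $\pi$ at most $O(\sqrt{\dim\tau})$ times. The proof rests on a sharp inequality for nilpotent orbits, which we derive from Berndtsson's positivity theorem in complex geometry.
\end{abstract}

\section{Introduction}
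\label{sec:introduction}

The usual way to measure the size of a smooth representation of a $p$-adic group is to count the vectors fixed by a small compact open subgroup. Along a tower of principal congruence subgroups, the growth of this count has been understood since the work of Howe and Harish-Chandra. A general open subgroup can look very different from a principal one, being deep in some directions and shallow in others. We show here that this freedom gains nothing: up to an $\eps$ in the exponent, the principal congruence subgroups have the most fixed vectors for their volume. The main step is a statement about nilpotent orbits in which no representations appear. We first recall how the two subjects are related.

\subsection{The Size of a Representation}
\label{sec:sizeintro}

Let $F$ be a finite extension of $\QQ_p$, with no restriction on $p$. Let $\mathbf G$ be a connected reductive group over $F$ that is not a torus, and let $G=\mathbf G(F)$. Write its Lie algebra as
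\[ \g=\z\oplus\g', \qquad \g'=\g_1\oplus\dots\oplus\g_k , \]
where $\z$ is the center and the $\g_j$ are simple ideals over $F$. Fix a Haar measure on the adjoint group $\mathbf G_{\mathrm{ad}}(F)$. For a compact open subgroup $J$ of $G$, let $v(J)$ be the measure of its image there.

Fix a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$ on $\g$ and a nontrivial additive character $\psi$ of $F$, and put $\hat f(Y)=\int_{\g} f(X)\psi(\langle X,Y\rangle)\,dX$. There are finitely many nilpotent $G$-orbits $\orb\subset\g'$. Each carries an invariant measure $\mu_{\orb}$, which is finite on bounded subsets of $\g$ by the theorem of Deligne and Ranga Rao \cite{Rao}.

Let $\pi$ be an irreducible smooth complex representation of $G$. The local character expansion (\cite{Howe}, \cite[Theorem 16.2]{HC}) provides numbers $c_{\orb}(\pi)$ such that
\begin{equation}\label{eq:expansion}
\Tr\int_{\g} f(X)\,\pi(\exp X)\,dX=\sum_{\orb}c_{\orb}(\pi)\,\mu_{\orb}(\hat f)
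\end{equation}
for all locally constant $f$ supported in a sufficiently small neighborhood of $0$. If $\orb$ is maximal, for the closure order, among the orbits with nonzero coefficient, then $c_{\orb}(\pi)>0$. This is due to M\oe glin and Waldspurger \cite{MW} for odd $p$, and to Varma \cite{Varma} for $p=2$.

\begin{definition}\label{def:delta}
For a nilpotent orbit $\orb$, let $d_j(\orb)$ be the dimension of its projection to $\g_j$. We set
\[ \delta(\orb)=\max_{1\le j\le k}\frac{d_j(\orb)}{2\dim\g_j}, \qquad
\delta(\pi)=\max\{\delta(\orb) : c_{\orb}(\pi)\ne0\} . \]
\end{definition}

When $k=1$, as for $\GL_r$, the number $\delta(\pi)$ is the Gelfand--Kirillov dimension of $\pi$ divided by $\dim\mathbf G_{\mathrm{ad}}$. In general, let $h$ be the largest Coxeter number of an absolutely simple factor of $\mathbf G$. A simple complex Lie algebra of rank $\ell$ and Coxeter number $h$ has dimension $\ell(h+1)$, and its nilpotent cone has dimension $\ell h$. Hence
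\begin{equation}\label{eq:half}
\delta(\pi)\le\frac{h}{2h+2}<\frac12 .
\end{equation}

\subsection{Nilpotent Orbits and Lattices}
\label{sec:orbitintro}

If a small subgroup $J$ is the exponential of a lattice, then \eqref{eq:expansion} expresses $\dim\pi^J$ in terms of the numbers $\mu_{\orb}(\Lambda)$, where $\Lambda$ is the dual lattice. In a principal congruence tower, the lattices $\Lambda$ are dilates of one another, and the homogeneity of $\mu_{\orb}$ gives the growth at once; see for example \cite{BM}. For general $J$ the shape of $\Lambda$ varies, and one must know how closely a lattice of given volume can follow the orbit $\orb$.

We answer this first over $\CC$, where ellipsoids play the role of lattices. For a nilpotent orbit of dimension $d$ in a simple Lie algebra of dimension $n$, we show that every complex ellipsoid $E$ has orbital measure $O(\vol(E)^{d/2n})$. This is Theorem~\ref{th:complex}. The reason is that the orbital integral of a Gaussian is a log-concave function of the Gaussian, while Schur's lemma computes the derivative of this function at the round Gaussian. We then rephrase the inequality as the convergence of an algebraic integral, and in that form it passes to $\QQ_p$.

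\subsection{Main Theorem}
\label{sec:statement}

Our result is as follows.

\begin{theorem}\label{th:main}
Let $\pi$ be an irreducible smooth representation of $G$.
\begin{enumerate}
\item For every $\eps>0$ there is a constant $C$, depending only on $\pi$ and $\eps$, such that
\[ \dim\Hom_J(\tau,\pi)\le C\left(\frac{\dim\tau}{v(J)}\right)^{\delta(\pi)+\eps} \]
for every compact open subgroup $J$ of $G$ and every irreducible smooth representation $\tau$ of $J$.
\item The exponent is optimal, already for trivial $\tau$. There are compact open subgroups $J_m$ with $v(J_m)\to0$, and a constant $c>0$, such that
\[ \dim\pi^{J_m}\ge c\,v(J_m)^{-\delta(\pi)} \]
for all large $m$.
\end{enumerate}
\end{theorem}

Two special cases are worth stating separately. In the first, the subgroup is fixed and $\tau$ varies.

\begin{corollary}\label{cor:Ktypes}
Let $K$ be a compact open subgroup of $G$, and $\pi$ a smooth representation of $G$ of finite length. There is a constant $C$ such that every irreducible representation $\tau$ of $K$ occurs in $\pi$ with multiplicity at most $C\sqrt{\dim\tau}$.
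\end{corollary}
\begin{proof}
The functor $\Hom_K(\tau,\cdot)$ is exact, so we may take $\pi$ irreducible. Now apply the theorem with $J=K$, and use \eqref{eq:half}.
\end{proof}

The second is a counting statement about flag varieties.

\begin{corollary}\label{cor:flags}
Suppose that $k=1$, and let $P=\mathbf P(F)$ be a parabolic subgroup of $G$. Put $\alpha=\dim(\mathbf G/\mathbf P)/\dim\mathbf G_{\mathrm{ad}}$. Then every compact open subgroup $J$ has $O_\eps(v(J)^{-\alpha-\eps})$ orbits on $G/P$, and the exponent $\alpha$ is optimal.
\end{corollary}
\begin{proof}
The number of orbits is $\dim C^\infty(G/P)^J$, and $C^\infty(G/P)$ has finite length. For $k=1$, the groups $J_m$ constructed in section~\ref{sec:proof} have images $\exp(p^{2m}\ad L')$ in the adjoint group, for a fixed lattice $L'\subset\g'$. Their orbits on the compact manifold $G/P$ are comparable to balls of radius $p^{-2m}$, so the number of these orbits has the order of magnitude of $v(J_m)^{-\alpha}$. This gives optimality. By part 2 of the theorem, it also shows that $\delta(\pi)\le\alpha$ for each irreducible subquotient $\pi$ of $C^\infty(G/P)$. Part 1 then gives the upper bound.
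\end{proof}

For example, an open subgroup of index $I$ in $\PGL_r(\ZZ_p)$ has at most $O_{r,p,\eps}(I^{1/(r+1)+\eps})$ orbits on $\PP^{r-1}(\QQ_p)$.

The closest earlier work is that of Glazer, Gordon and Hendel \cite{GGH}, which gives the best bounds known to us in this generality. They prove that the character of $\pi$ is locally in $L^{1+\eta}$ for all $\eta<2/h$. By H\"older's inequality, this bounds $\dim\pi^J$ for arbitrary $J$ with the exponent $h/(h+2)+\eps$. For $K$-types they obtain the exponent $(h-2)/(h+2)+\eps$. Both exponents tend to $1$ with the rank. Theorem~\ref{th:main} replaces the first by the optimal one for every $\pi$, and it improves the second whenever $h\ge5$. Arbitrary open subgroups also appear in the work of Finis and Lapid \cite{FL} and of Abert et al.\ \cite{ABB} on limit multiplicities, and our passage from subgroups to lattices begins as in \cite[\S2.2]{FL}.

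Some of our other tools have their origin in analysis. Bounding a measure on all ellipsoids by a power of their volume is a condition studied by Oberlin \cite{Oberlin}, and the relation of such conditions to integrals of determinants is developed by Gressman \cite{Gressman}. The convexity that we use is Berndtsson's \cite{Berndtsson}. It is applied to finite-dimensional spaces of Hermitian forms in much the same way in the theory of balanced metrics \cite{BBGZ}. The comparison of complex and $p$-adic integrals on a resolution of singularities is Igusa's method \cite{Igusa}.

Several questions remain. The constant in Theorem~\ref{th:main} depends on $\pi$, and we make no attempt to control this dependence. The complex inequality holds without an $\eps$, and we do not know whether the same is true over $\QQ_p$. Finally, although $\delta(\pi)$ is the right exponent when $J$ is allowed to vary, it need not be the right one for the $K$-types of a single subgroup. For $h\le4$ and generic $\pi$, the bound of \cite{GGH} shows that it is not.

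\section{Open subgroups and their characters}
\label{sec:subgroups}

Restriction of scalars from $F$ to $\QQ_p$ leaves $G$ unchanged and multiplies all dimensions by $[F:\QQ_p]$. The ideals $\g_j$ remain simple, so $\delta(\pi)$ is unchanged as well. We therefore assume from now on that $F=\QQ_p$, and all lattices will be $\ZZ_p$-lattices. For lattices $\Lambda$ and $\Lambda'$, the symbol $[\Lambda,\Lambda']$ denotes the $\ZZ_p$-span of the brackets.

\subsection{Uniform subgroups}
\label{sec:uniform}

Fix $\pi$. Choose a lattice
\[ L=L_{\z}\oplus L', \qquad L'=L_1\oplus\dots\oplus L_k, \]
adapted to the decomposition of $\g$, with $[L,L]\subset p^2L$. We take $L$ so small that \eqref{eq:expansion} holds for functions supported in $L$, and that $\exp$ maps $L$ and $\ad L'$ bijectively onto uniform pro-$p$ subgroups of $G$ and of the adjoint group. These maps carry Haar measures to Haar measures. Put $U=\exp L$.

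We need three standard facts from \cite{DDMS}; see also the summary in \cite[\S2.2]{FL}.
\begin{enumerate}
\item There is a constant $c_0$ such that every open subgroup of $U$ contains an open uniform subgroup of index at most $c_0$.
\item The logarithm of an open uniform subgroup of $U$ is a lattice closed under the bracket.
\item If $M\subset L$ is a $\ZZ_p$-submodule with $[M,M]\subset p^2M$, then $\exp M$ is a uniform subgroup. Its Frattini subgroup is $\exp(pM)$, and $\log$ identifies the Frattini quotient with $M/pM$.
\end{enumerate}
We also use the fact that the term of degree $i$ in the Campbell--Hausdorff series is $p^{-(i-1)}$ times a $\ZZ_p$-linear combination of Lie monomials of degree $i$ \cite[Chapter II, \S8]{Bourbaki}. This property is preserved by substitution of one series into another, so it holds for the logarithm of any finite product of exponentials.

\subsection{A preliminary reduction}
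\label{sec:reduction}

The next lemma replaces a subgroup and a character by linear data, at a bounded cost in the index.

\begin{lemma}\label{lem:linearize}
There is a constant $c_1$ with the following property. Let $H$ be an open subgroup of $U$, and $\chi:H\to\CC^\times$ a smooth character. Then there is a lattice $\Lambda\subset L$ with $[\Lambda,\Lambda]\subset\Lambda$ such that $\exp\Lambda$ is a subgroup of $H$ of index at most $c_1$, and $\chi\circ\exp$ is an additive character of $\Lambda$ that is trivial on $[\Lambda,\Lambda]$.
\end{lemma}
\begin{proof}
Choose an open uniform subgroup $V\subset H$ of index at most $c_0$. Put $\Lambda_0=p^4\log V$ and $M=[\Lambda_0,\Lambda_0]$. Then $M\subset p^4\Lambda_0$, and so $[\Lambda_0,M]\subset p^4M$. In particular $\exp M$ is a uniform subgroup. A Lie monomial of degree $i\ge2$ in elements of $\Lambda_0$ lies in $p^{4(i-2)}M$. Thus, in the logarithm of a product of elements of $\exp\Lambda_0$, each term of degree $i\ge3$ lies in $p^{3i-7}M\subset pM$.

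For $X,Y\in\Lambda_0$ it follows that
\[ \log(e^Xe^Ye^{-X}e^{-Y})\in[X,Y]+pM . \]
These commutators therefore lie in $\exp M$ and generate its Frattini quotient, so they generate a dense subgroup of $\exp M$. Hence $\chi$ is trivial on $\exp M$.

Now let $\Lambda=p\Lambda_0$. For $X,Y\in\Lambda$ we have $\frac12[X,Y]\in M$, even if $p=2$, and so
\[ \log(e^Xe^Ye^{-X-Y})\in\tfrac12[X,Y]+pM\subset M . \]
Thus $\chi(e^{X+Y})=\chi(e^X)\chi(e^Y)$. Since $[\Lambda,\Lambda]\subset M\subset\Lambda$, the lemma holds with $c_1=c_0p^{5\dim\g}$.
\end{proof}

For a lattice $\Lambda\subset\g$, let $\Lambda^\perp$ be the set of $Y\in\g$ with $\psi(\langle X,Y\rangle)=1$ for all $X\in\Lambda$.

\begin{lemma}\label{lem:count}
Let $\Lambda\subset L$ be a lattice such that $\exp\Lambda$ is a subgroup. Let $\xi\in\g$, and suppose that $\chi(e^X)=\psi(\langle X,\xi\rangle)$ defines a character of this subgroup. Then
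\[ \dim\Hom_{\exp\Lambda}(\chi,\pi)=\sum_{\orb}c_{\orb}(\pi)\,\mu_{\orb}(\xi+\Lambda^\perp). \]
\end{lemma}
\begin{proof}
In \eqref{eq:expansion}, take $f(X)=\vol(\Lambda)^{-1}\psi(-\langle X,\xi\rangle)$ on $\Lambda$, and $f=0$ elsewhere. The operator on the left is the projection onto the $\chi$-isotypic subspace, and $\hat f$ is the indicator function of $\xi+\Lambda^\perp$.
\end{proof}

\section{A bound on complex orbital measures}
\label{sec:complex}

This section is independent of the previous one. Let $\s=\bigoplus\s_i$ be a complex semisimple Lie algebra of dimension $n$, with simple ideals $\s_i$. Let $\OO=\prod\OO_i$ be a nonzero nilpotent orbit of dimension $d$, and put $\delta=d/2n$. We assume that
\begin{equation}\label{eq:balanced}
\frac{\dim\OO_i}{2\dim\s_i}=\delta\qquad\text{for all } i .
\end{equation}

The orbit carries the Kirillov--Kostant symplectic form $\omega$, given by
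\[ \omega_X([A,X],[B,X])=\langle X,[A,B]\rangle . \]
Let $\Omega=\omega^{d/2}$, and let $\mu=|\Omega|^2$ be the associated measure. It is finite on bounded subsets of $\s$ \cite{Rao}. Multiplication by $t\in\CC^\times$ preserves $\OO$ and pulls $\omega$ back to $t\omega$, so
\begin{equation}\label{eq:homogeneous}
\mu(tS)=|t|^d\mu(S).
\end{equation}
Fix a Hermitian norm $|\cdot|$ on $\s$ that is invariant under a maximal compact subgroup of the adjoint group, and let $B$ be its unit ball.

\begin{theorem}\label{th:complex}
There is a constant $C$ such that
\[ \mu(Y+AB)\le C\,|\det A|^{2\delta} \]
for all $Y\in\s$ and all $A\in\GL(\s)$.
\end{theorem}

By \eqref{eq:homogeneous}, no other exponent is possible here. We prove the theorem in two steps.

\subsection{Concavity}

The input from complex geometry is the following special case of \cite[Theorem 1.2]{Berndtsson}.

\begin{theorem}[Berndtsson]\label{th:berndtsson}
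Let $Z$ be a smooth projective complex variety, with canonical bundle $K_Z$, and let $E$ be a line bundle on $Z$. Give the pullback of $E$ to $\CC\times Z$ a smooth Hermitian metric of semipositive curvature. Then the resulting $L^2$ metric on the trivial bundle over $\CC$ with fiber $H^0(Z,K_Z\otimes E)$ has semipositive curvature. In particular, if this fiber is spanned by one nonzero section $u$, then $\zeta\mapsto-\log\|u\|_\zeta^2$ is subharmonic.
\end{theorem}

To allow for the translation by $Y$, we add one coordinate. Let
\[ W=\s\oplus\CC, \qquad M=\OO\times\CC\subset W\smallsetminus\{0\}. \]
Then $M$ is a smooth irreducible cone. With $z$ the coordinate on $\CC$, the top form $\Omega\wedge dz$ vanishes nowhere on $M$ and is homogeneous of degree $w=d/2+1$. Let $\nu=|\Omega\wedge dz|^2$. For a positive definite Hermitian form $q$ on $W$, put
\[ \Phi(q)=\int_M e^{-q}\,d\nu . \]
Since $\nu$ is homogeneous and finite on bounded sets, this integral converges, and it may be differentiated under the integral sign.

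\begin{proposition}\label{prop:concave}
Let $x_0,\dots,x_n$ be linear coordinates on $W$, and let $a_0,\dots,a_n$ be real numbers. Put $q_s=\sum_i e^{sa_i}|x_i|^2$. Then $s\mapsto\log\Phi(q_s)$ is concave on $\RR$.
\end{proposition}
\begin{proof}
Let $S=M/\CC^\times\subset\PP(W)$, and let $\overline S$ be its closure. Nilpotent orbits are finite in number and have even dimension, so $\overline S\smallsetminus S$ has codimension at least two in $\overline S$. Choose a projective resolution $\rho:Z\to\overline S$ that is an isomorphism over $S$, and let $E=\rho^*\mathcal O(w)$.

Let $\sigma$ be a local holomorphic section of $M\to S$, and let $y$ be local coordinates on $S$. In the chart $(t,y)\mapsto t\sigma(y)$, homogeneity gives
\[ \Omega\wedge dz=u(y)\,t^{w-1}\,dt\wedge dy . \]
Replacing $\sigma$ by $g\sigma$ multiplies $u$ by $g^w$. The forms $u(y)\,dy$ thus define a nowhere vanishing section $u$ of $K_Z\otimes E$ over $S$. Integrating first over $t$, we find
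\begin{equation}\label{eq:norm}
\Phi(q)=c_w\int_S \frac{|u(y)\,dy|^2}{q(\sigma(y))^{w}},
\end{equation}
with $c_w>0$ independent of $q$. The integral on the right is the squared $L^2$ norm of $u$ for the smooth metric that $q$ induces on $E$. It is finite, so $u$ extends holomorphically to $Z$.

Any section of $K_Z\otimes E$ restricts on $S$ to $fu$, for some regular function $f$. By the remark on codimension, $f$ extends to the normalization of $\overline S$, which is irreducible and projective. So $f$ is constant, and $H^0(Z,K_Z\otimes E)=\CC u$.

Over $\zeta\in\CC$, give $E$ the metric induced by $q_{\operatorname{Re}\zeta}$. If $\sigma$ is now any local holomorphic lift of $\rho$ to $W\smallsetminus\{0\}$, the local weight of this metric is
\[ w\log\sum_i\bigl|e^{\zeta a_i/2}\,x_i(\sigma(y))\bigr|^2 . \]
This function is smooth and plurisubharmonic in $(\zeta,y)$. By Theorem~\ref{th:berndtsson} and \eqref{eq:norm}, the function $-\log\Phi(q_{\operatorname{Re}\zeta})$ is subharmonic. Since it depends only on $\operatorname{Re}\zeta$, it is convex.
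\end{proof}

\subsection{The round Gaussian}

Let $q_0(X,z)=|X|^2+|z|^2$. Determinants of Hermitian forms on $W$ will be taken relative to $q_0$.

\begin{lemma}\label{lem:gaussian}
If $q\ge q_0$, then $\Phi(q)\le\Phi(q_0)(\det q)^{-\delta}$.
\end{lemma}
\begin{proof}
Let $\mathbb E$ denote expectation for the probability measure $\Phi(q_0)^{-1}e^{-q_0}\nu$. This measure is a product of measures on the $\OO_i$ and on $\CC$, and it is invariant under the maximal compact subgroup. The spaces $\s_i$ and $\CC$ are pairwise inequivalent irreducible representations of that group. By Schur's lemma, the Hermitian form $x\mapsto\mathbb E|x|^2$ on $W^*$ makes their duals orthogonal, and is a multiple of the squared norm on each of them.

To compute the multiples, apply \eqref{eq:homogeneous} to $\OO_i$. It shows that the integral of $e^{-b|X_i|^2}$ over $\OO_i$ is proportional to $b^{-\dim\OO_i/2}$. Differentiating at $b=1$ gives $\mathbb E|X_i|^2=\frac12\dim\OO_i$. By \eqref{eq:balanced}, the multiple for $\s_i$ is therefore $\delta$. The multiple for $\CC$ is $\mathbb E|z|^2=1$, which exceeds $\delta$. Hence
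\begin{equation}\label{eq:moments}
\mathbb E|x|^2\ge\delta\qquad\text{for every linear form $x$ on $W$ of norm $1$.}
\end{equation}

Choose coordinates $x_i$, orthonormal for $q_0$, in which $q=\sum e^{a_i}|x_i|^2$. Then all $a_i\ge0$, and $\sum a_i=\log\det q$. With $q_s$ as in Proposition~\ref{prop:concave}, concavity and \eqref{eq:moments} give
\[ \log\frac{\Phi(q)}{\Phi(q_0)}\le\frac{d}{ds}\Big|_{s=0}\log\Phi(q_s)
=-\sum_i a_i\,\mathbb E|x_i|^2\le-\delta\log\det q . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
Replacing $(Y,A)$ by $(tY,tA)$ multiplies both sides of the inequality by $|t|^d$. So we may assume that $|Y|\le1$ and that $A$ has operator norm at most $1$. Consider the form
\[ q(X,z)=2\,|A^{-1}(X-zY)|^2+3|z|^2 . \]
It satisfies
\[ q(X,z)\ge2|X-zY|^2+2|zY|^2+|z|^2\ge q_0(X,z), \]
and $\det q=3\cdot2^n|\det A|^{-2}$. Lemma~\ref{lem:gaussian} thus gives $\Phi(q)\le\Phi(q_0)|\det A|^{2\delta}$.

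On the other hand, if $X\in z(Y+AB)$, then $q(X,z)\le5|z|^2$. By \eqref{eq:homogeneous},
\[ \Phi(q)\ge\mu(Y+AB)\int_{\CC}|z|^d e^{-5|z|^2}\,|dz|^2 . \]
The last integral is a positive constant, and the theorem follows.
\end{proof}

\section{Passage to the $p$-adic numbers}
\label{sec:padic}

Now let $\s$ be a simple Lie algebra of dimension $n$ over $\QQ_p$. Let $\OO$ be the orbit of a nilpotent element of $\s$ under the adjoint algebraic group. It is a smooth, geometrically irreducible $\QQ_p$-variety. Let $d$ be its dimension, and put $\delta=d/2n$. The form $\Omega=\omega^{d/2}$ is defined over $\QQ_p$. It gives a measure $\mu_p=|\Omega|_p$ on $\OO(\QQ_p)$, which satisfies
\begin{equation}\label{eq:phomogeneous}
\mu_p(tS)=|t|_p^{d/2}\mu_p(S)\qquad(t\in\QQ_p^\times).
\end{equation}
For $\OO=0$ we take $\mu_p$ to be the unit mass.

\begin{proposition}\label{prop:padic}
Let $L_0$ be a lattice in $\s$, and let $\eta>0$. There is a constant $C$ such that
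\[ \mu_p(\xi+\Lambda)\le C\,[L_0:\Lambda]^{-\delta+\eta} \]
for all lattices $\Lambda\subset L_0$ and all $\xi\in L_0$.
\end{proposition}
\begin{proof}
We may assume that $\OO\ne0$. Fix a field embedding $\QQ_p\to\CC$. The Galois group of $\QQ_p$ permutes the absolutely simple ideals of $\s$ transitively, and it preserves $\OO$. Hence $\OO(\CC)$ satisfies \eqref{eq:balanced}, and Theorem~\ref{th:complex} applies to it. In particular all its components are nonzero, so $\OO$ spans $\s$.

Use a basis of $L_0$ to define determinants. Let $N>n$. For each subset $T\subset\{1,\dots,N\}$ with $n$ elements, define a polynomial on $\s^{N+1}$ by
\[ \Delta_T(X_0,\dots,X_N)=\det(X_t-X_0)_{t\in T}. \]
Since $\OO$ spans $\s$ and $0$ lies in its closure, $\Delta_T$ is not identically zero on $\OO^{N+1}$. Write $|\Delta|=\max_T|\Delta_T|$ on complex points, and $|\Delta|_p=\max_T|\Delta_T|_p$ on $p$-adic points. Fix a real number $s$ with $0<s<\delta(N-n)$.

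We first claim that $|\Delta|^{-2s}$ is integrable, for $\mu^{\otimes(N+1)}$, on every bounded subset of $\OO(\CC)^{N+1}$. Consider the points of such a subset at which $0<|\Delta|\le r$ and the maximum is attained at a given $T$. At such a point, Cramer's rule shows that for each $i\in\{1,\dots,N\}\smallsetminus T$,
\[ X_i=X_0+\sum_{t\in T}b_t(X_t-X_0)\qquad\text{with } |b_t|\le1 . \]
Once $X_0$ and the $X_t$ for $t\in T$ are fixed, each of the other $N-n$ points therefore lies in an ellipsoid $X_0+AB$ with $|\det A|=O(r)$. By Theorem~\ref{th:complex} and Fubini's theorem, the set under consideration has measure $O(r^{2\delta(N-n)})$. The set where $|\Delta|=0$ has measure zero. Summing over $T$ and over $r=1,\frac12,\frac14,\dots$ proves the claim.

By Hironaka's theorem, there is a proper birational morphism $Z\to\overline{\OO}{}^{\,N+1}$ over $\QQ_p$, with $Z$ smooth, that has the following property. The ideal generated by the $\Delta_T$ pulls back to the ideal of a divisor $\sum a_iE_i$, the product of the $N+1$ copies of $\Omega$ pulls back to a rational top form with divisor $\sum e_iE_i$, and $\sum E_i$ has simple normal crossings. Near a general complex point of $E_i$, the claim says that $|y|^{2e_i-2sa_i}$ is integrable near $y=0$ in $\CC$. Thus
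\begin{equation}\label{eq:discrepancy}
e_i-sa_i>-1\qquad\text{for all } i .
\end{equation}

We now use the same resolution over $\QQ_p$. The inverse image of $L_0^{N+1}$ in $Z(\QQ_p)$ is compact. Each of its points has analytic coordinates in which the pullback of $|\Delta|_p^{-s}\mu_p^{\otimes(N+1)}$ is a constant multiple of $\prod|y_i|_p^{e_i-sa_i}\,|dy|_p$, the product running over the $E_i$ through that point. By \eqref{eq:discrepancy} this is integrable. Proper subvarieties of $\OO^{N+1}$ have measure zero, so
\[ C_N=\int_{(\OO(\QQ_p)\cap L_0)^{N+1}}|\Delta|_p^{-s}\,d\mu_p^{\otimes(N+1)}<\infty . \]

Finally, if $X_0,\dots,X_N$ all lie in $\xi+\Lambda$, then their differences lie in $\Lambda$, and so $|\Delta|_p\le[L_0:\Lambda]^{-1}$. Therefore
\[ \mu_p(\xi+\Lambda)^{N+1}\,[L_0:\Lambda]^{s}\le C_N . \]
It remains to choose $N$ and $s$ with $s/(N+1)\ge\delta-\eta$.
\end{proof}

In the application the lattices are large rather than small, and there may be several simple factors. We return to the notation of section~\ref{sec:sizeintro}, with $F=\QQ_p$. A nilpotent $G$-orbit $\orb$ is an open subset of a product $\prod_j\OO_j(\QQ_p)$, with $\OO_j\subset\g_j$ as above. Its measure $\mu_{\orb}$ is a positive multiple of the restriction of the product of the corresponding measures $\mu_{p,j}$.

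\begin{corollary}\label{cor:large}
Let $L_0=\bigoplus_jL_{0,j}$ be a lattice in $\g'$, with $L_{0,j}\subset\g_j$, and let $\eta>0$. There is a constant $C$ with the following property. Let $R\ge1$ be a power of $p$, let $\Lambda\supset L_0$ be a lattice in $\g'$, and let $\xi\in\g'$ satisfy $\xi+\Lambda\subset R^{-1}L_0$. Then
\[ \mu_{\orb}(\xi+\Lambda)\le C\,R^{\eta}\,[\Lambda:L_0]^{\delta(\orb)} . \]
\end{corollary}
\begin{proof}
Suppose first that $\g'$ is simple of dimension $n$, and put $I=[\Lambda:L_0]$. Then $R\xi\in L_0$, and $R\Lambda$ has index $R^n/I$ in $L_0$. Apply \eqref{eq:phomogeneous} and Proposition~\ref{prop:padic}, the latter with $\eta/n$ in place of $\eta$. Since $d/2=n\delta$, we get
\[ \mu_p(\xi+\Lambda)=R^{d/2}\mu_p(R\xi+R\Lambda)\le C\,R^{d/2}(R^n/I)^{-\delta+\eta/n}\le C\,R^\eta I^{\delta}. \]

In general, let $\Lambda_j$ be the projection to $\g_j$ of $\Lambda\cap(\g_1\oplus\dots\oplus\g_j)$. Then $\Lambda_j\supset L_{0,j}$ and $[\Lambda:L_0]=\prod_j[\Lambda_j:L_{0,j}]$. Among the points of $\xi+\Lambda$ with given components in $\g_{j+1},\dots,\g_k$, the components in $\g_j$ lie in a single coset of $\Lambda_j$, and this coset is contained in $R^{-1}L_{0,j}$. Integrating over one factor at a time, and using the simple case with $\eta/k$, we obtain
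\[ \mu_{\orb}(\xi+\Lambda)\le C\,R^\eta\prod_j[\Lambda_j:L_{0,j}]^{d_j(\orb)/(2\dim\g_j)}\le C\,R^\eta\,[\Lambda:L_0]^{\delta(\orb)} . \qedhere \]
\end{proof}

\section{Proof of main theorem}
\label{sec:proof}

We keep the lattice $L$ and the group $U=\exp L$ of section~\ref{sec:uniform}. Implied constants may depend on $G$, $\pi$, $L$ and $\eps$, but never on $J$ or $\tau$.

\begin{proof}[Proof of Theorem~\ref{th:main}, part 1]
By Bruhat--Tits theory \cite{Tits}, every compact subgroup of $G$ is conjugate to a subgroup of one of finitely many compact open subgroups. Conjugating the pair $(J,\tau)$ changes neither side of the inequality. We may therefore assume that $J_1=J\cap U$ has index $O(1)$ in $J$.

Let $\tau_1$ be an irreducible constituent of the restriction of $\tau$ to $J_1$. It factors through a finite $p$-group, and such groups are monomial. Thus $\tau_1=\Ind_H^{J_1}\chi$ for a character $\chi$ of an open subgroup $H$, with $[J_1:H]\le\dim\tau$. Let $\Lambda$ be the lattice attached to $(H,\chi)$ by Lemma~\ref{lem:linearize}. By Frobenius reciprocity,
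\begin{equation}\label{eq:chain}
\begin{split}
\dim\Hom_J(\tau,\pi)&\le\dim\Hom_{J_1}(\tau_1,\pi)\\
&=\dim\Hom_H(\chi,\pi)\le\dim\Hom_{\exp\Lambda}(\chi,\pi).
\end{split}
\end{equation}

Let $\Lambda'$ be the projection of $\Lambda$ to $\g'$, and put $I=[L':\Lambda']$. The image of $\exp\Lambda$ in the adjoint group is $\exp(\ad\Lambda')$, so $v(\exp\Lambda)=v(U)/I$. Since $[J:\exp\Lambda]=O(\dim\tau)$, it follows that
\begin{equation}\label{eq:index}
I=O\bigl(\dim\tau/v(J)\bigr).
\end{equation}

Choose $\xi\in\g$ with $\chi(e^X)=\psi(\langle X,\xi\rangle)$ for $X\in\Lambda$. By Lemma~\ref{lem:count}, the last dimension in \eqref{eq:chain} equals $\sum c_{\orb}(\pi)\mu_{\orb}(\xi+\Lambda^\perp)$. This vanishes unless $\xi+\Lambda^\perp$ meets $\g'$, so we may take $\xi\in\g'$. Put
\[ \Lambda^*=\Lambda^\perp\cap\g', \qquad L_0=L^\perp\cap\g' . \]
These are the duals in $\g'$ of $\Lambda'$ and $L'$. Hence $L_0$ is a direct sum of lattices in the $\g_j$, it has index $I$ in $\Lambda^*$, and $\mu_{\orb}(\xi+\Lambda^\perp)=\mu_{\orb}(\xi+\Lambda^*)$.

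We must still bound the size of $\xi$. Since $\g'$ is semisimple, there is an integer $b\ge0$ with $[L',L']\supset p^bL'$. As $\Lambda'\supset IL'$, we have
\[ [\Lambda,\Lambda]=[\Lambda',\Lambda']\supset p^bI^2L' . \]
Every element of $\xi+\Lambda^*$ induces the character $\chi\circ\exp$ on $\Lambda$, and that character is trivial on $[\Lambda,\Lambda]$. Therefore $\xi+\Lambda^*\subset R^{-1}L_0$ with $R=p^bI^2$. Corollary~\ref{cor:large}, with $\eta=\eps/2$, now gives
\[ \mu_{\orb}(\xi+\Lambda^*)=O\bigl(I^{\delta(\orb)+\eps}\bigr). \]
Summing over the orbits with $c_{\orb}(\pi)\ne0$, and using \eqref{eq:chain} and \eqref{eq:index}, we obtain the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, part 2]
Let $\mathcal S$ be the set of orbits with $c_{\orb}(\pi)\ne0$. Choose an index $j$ at which the maximum defining $\delta(\pi)$ is attained, and let $D$ be the largest value of $d_j(\orb)$ on $\mathcal S$. Thus $\delta(\pi)=D/(2\dim\g_j)$. For integers $m,a\ge0$, put
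\[ \Lambda_{m,a}=L_{\z}\oplus p^{2m}L_j\oplus\bigoplus_{i\ne j}p^{2a}L_i . \]
Its exponential is a subgroup of $U$. By the Jacobson--Morozov theorem, applied in each factor, every nilpotent $G$-orbit is stable under multiplication of any one component by a nonzero square. Lemma~\ref{lem:count} and \eqref{eq:phomogeneous} therefore give
\[ \dim\pi^{\exp\Lambda_{m,a}}=\sum_{\orb\in\mathcal S}c_{\orb}(\pi)\,\mu_{\orb}(L^\perp)\,p^{m\,d_j(\orb)}\,p^{a(\dim\orb-d_j(\orb))} . \]
Here $\mu_{\orb}(L^\perp)>0$, because $0$ lies in the closure of $\orb$.

The right side is a polynomial in $p^m$ of degree at most $D$, and its coefficient in degree $D$ is a polynomial in $p^a$. The top term of the latter comes from the orbits of largest dimension among those in $\mathcal S$ with $d_j(\orb)=D$. Each such orbit is maximal in $\mathcal S$: a different orbit containing it in its closure would have $d_j\ge D$ and larger dimension. The coefficients $c_{\orb}(\pi)$ of these orbits are thus positive, by \cite{MW,Varma}. So we can fix $a$ for which the coefficient of $p^{mD}$ is positive.

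Let $J_m=\exp\Lambda_{m,a}$. Then $\dim\pi^{J_m}$ is asymptotic to a positive multiple of $p^{mD}$, while $v(J_m)$ is a constant multiple of $p^{-2m\dim\g_j}$. This proves the lower bound.
\end{proof}

\end{document}
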